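# Zero sets and interpolation in Hardy spaces of Dirichlet series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Seip left open whether, for $p>2$, every bounded Blaschke sequence in $\operatorname{Re}s>1/2$ lies in the zero set of a nonzero Dirichlet series in $\mathcal H^p$. We show that the answer is no for every $p>2$, and we find the critical exponent $\gamma_p$ for the sufficiency of $\sum(\operatorname{Re}s_j-1/2)^\gamma<\infty$. For example, $\gamma_4=(e\log2)/2$. We also answer a question of Saksman and Seip: bounded Carleson sequences are always interpolating for $\mathcal H^p$ exactly when $p\le2$. Finally, for $p>2$ we find the critical exponents for tangential convergence and for Sobolev regularity on the line $\operatorname{Re}s=1/2$.

## 1. Introduction

For $0<p<\infty$, let $\mathcal H^p$ be the completion of the Dirichlet polynomials under
$$\|f\|_p^p=\lim_{T\to\infty}\frac1{2T}\int_{-T}^T|f(it)|^p\,dt .$$
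Its elements are holomorphic in $\mathbb C_{1/2}=\{\operatorname{Re}s>1/2\}$. For a bounded sequence $(s_j)$ in $\mathbb C_{1/2}$, put $x_j=\operatorname{Re}s_j-1/2$. The sequence is called:

- a *zero sequence* for $\mathcal H^p$ if some nonzero $f\in\mathcal H^p$ vanishes on it, counting multiplicities, and a *uniqueness set* otherwise;
- *interpolating* for $\mathcal H^p$ if $f(s_j)=v_j$ has a solution $f\in\mathcal H^p$ whenever $\sum|v_j|^px_j<\infty$;
- a *Carleson sequence* if it is hyperbolically separated and $\sum x_j\delta_{s_j}$ is a Carleson measure for the half-plane.

### Previous results

Seip [Se] proved that a bounded sequence is a zero sequence for $\mathcal H^2$ if and only if it satisfies the Blaschke condition $\sum x_j<\infty$. For $p>2$ this condition is necessary, and he left open whether it is sufficient [Se, §4]. His results show that $\sum x_j^\gamma<\infty$ suffices with $\gamma=2^{4/p-2}$ for $2<p<4$, and with $\gamma=2/p$ for $p=4,8,16,\dots$. I know of no earlier necessary condition beyond Blaschke's.

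Olsen and Seip [OSe] proved that bounded Carleson sequences are interpolating for $\mathcal H^2$. Saksman and Seip [SaS, §2] recorded that this persists when $1/p$ is an even integer, and asked about the other values of $p$.

Chen, Fang, Guo, Hou, Shao and Zhou [C+] recently proved that for $p>2$ the boundary values on $\operatorname{Re}s=1/2$ are locally in $L^p$. We do not use that theorem. For $p=2$ the boundary values have no local regularity beyond that of classical $H^2$ functions [OSa].

### New results

For $2<p<\infty$, put
$$r=\frac p2,\qquad u=\frac{\log r}{r-1},\qquad \gamma_p=ue^{1-u},\qquad \alpha_p=\frac1p\Big(1-\frac{1+\log u}{u}\Big).$$
Then $0<\gamma_p<1$ and $0<\alpha_p<1/2$.

**Theorem A.** *Let $2<p<\infty$.*

1. *If $0<\gamma<\gamma_p$, every bounded sequence with $\sum x_j^\gamma<\infty$ is a zero sequence for $\mathcal H^p$.*
2. *If $\gamma>\gamma_p$, some bounded sequence with $\sum x_j^\gamma<\infty$ is a uniqueness set for $\mathcal H^p$.*
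3. *The bounded Carleson sequence*
$$Z_*=\{\tfrac12+2^{-k}+il\,k^22^{-k}:\ k\ge1,\ 0\le l\le 2^k/k^2\}$$
*is a uniqueness set for every $\mathcal H^p$ with $p>2$.*

**Theorem B.** *Let $0<p<\infty$. Every bounded Carleson sequence is interpolating for $\mathcal H^p$ if and only if $p\le2$.*

**Theorem C.** *Let $2<p<\infty$.*

1. *Let $\gamma_p<\gamma\le1$ and $f\in\mathcal H^p$. For almost every $t_0$ and every $C$, the function $f(\frac12+x+it)$ has a finite limit as $x\downarrow0$ with $|t-t_0|\le Cx^\gamma$. This assertion is false for $0<\gamma<\gamma_p$.*
2. *If $0\le\alpha<\alpha_p$, the boundary function $f(\frac12+i\,\cdot)$ of every $f\in\mathcal H^p$ lies in $W^{\alpha,2}_{\rm loc}(\mathbb R)$. This assertion is false for $\alpha>\alpha_p$.*

For $p=4$, the results of [Se] place the critical exponent for zeros in $[1/2,1]$. By Theorem A it equals $(e\log2)/2=0.942\ldots$. Also
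$$4\alpha_4=1-\frac{1+\log\log2}{\log2}=0.086\ldots$$
is the Erdős–Tenenbaum–Ford constant. The endpoint cases $\gamma=\gamma_p$ and $\alpha=\alpha_p$ are not decided here.

### Method

In the terminology of Defant and Schoolmann [DS], a Hardy space of Dirichlet series lives on a *Dirichlet group*, a compact abelian group $G$ with a continuous homomorphism $\beta:\mathbb R\to G$ of dense range, and Fourier analysis on $\mathbb R$ can be pushed forward to $G$ along $\beta$.

We push forward Calderón's reproducing formula (§4). Each wavelet has many lifts to $G$, indexed by probability measures on the integers. Choosing these measures to suit $p$ gives the constructions in §§5–7.

The matching upper bounds (§3) come from splitting integers by their number of prime factors, as in Erdős's argument for the multiplication table. The passage from tangential limits to uniqueness sets follows Nagel, Rudin and Shapiro [NRS].

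## 2. Preliminaries

The letter $q$ always denotes a prime. Let $G=\mathbb T^\infty$ be the group of completely multiplicative functions $\chi:\mathbb N\to\mathbb T$, with Haar expectation $\mathbb E$, and let $\beta(t)(n)=n^{-it}$. Identifying $\sum a_nn^{-s}$ with $\sum a_n\chi(n)$ embeds $\mathcal H^p$ isometrically in $L^p(G)$.

Write $\Pi=\{\operatorname{Re}w>0\}$ and $f^\sharp(w)=f(\frac12+w)$. For a function $P$ on $G$, write $P(\chi;t)=P(\chi\beta(-t))$.

We use the following known facts.

**(F1)** The prime number theorem gives $\sum_{\log q\le v}(\log q)/q=v+c+O_N(v^{-N})$ for $v\ge1$ and every $N$. In particular,
$$\sum_{v\le\log q<v+1}\frac{\log q}q\lesssim1,\qquad \sum_{\log q\le v}\frac1q=\log v+c'+O(v^{-2}).$$

**(F2)** For $f\in H^k(\mathbb T^d)$ and $z\in\mathbb D^d$, we have $|f(z)|^k\le\|f\|_k^k\prod_i(1-|z_i|^2)^{-1}$.

**(F3)** Gallagher's inequality: for a bounded interval $I$,
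$$\int_I\Big|\sum_n c_nn^{-it}\Big|^2dt\lesssim_I\sum_{l\ge0}\Big(\sum_{l\le\log n<l+1}|c_n|\Big)^2.$$

**(F4)** Let $1<p<\infty$. The partial sum operators are uniformly bounded on $\mathcal H^p$ [DS, Theorem 4.16]. For $\kappa\in L^1(\mathbb R)$, the multiplier $a_n\mapsto\widehat\kappa(\log n)a_n$ has norm at most $\|\kappa\|_1$, because it is convolution with the push-forward of $\kappa$ [DS, Lemma 3.12].

**(F5)** The Lusin–Privalov theorem: a holomorphic function on a half-plane with nontangential limit zero on a set of positive measure vanishes identically.

For $p>2$, put
$$h(a)=a-a\log a,\qquad a_0=e^{1-ru},\qquad a_1=\frac1{ru}.$$
We have $1/r<u<1$, $ra_0=e^{1-u}$ and $ra_1=1/u$. Thus $a_0,a_1\in(1/r,1)$, and substitution gives
$$h(a_0)=h(ra_0)=\gamma_p,\qquad 1-h(a_1)=2\alpha_p,\qquad 1-h(ra_1)=p\alpha_p.\tag{1}$$

## 3. Boundary regularity and uniqueness sets

Let $p>2$ and $\|f\|_p\le1$. Put $y_j=\exp(2^j)$, and fix $j_0\ge2$ with $y_{j_0}\ge2e^2r$.

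Let $f_j$ be the part of $f$ supported on integers with no prime factor above $y_j$. It is a conditional expectation of $f$, and it is holomorphic for $\operatorname{Re}s>0$. With $d_j=f_j-f_{j-1}$, we have $\|d_j\|_p\le2$ and
$$f=f_{j_0}+\sum_{j>j_0}d_j\quad\text{on }\mathbb C_{1/2}.$$

**Lemma 1.** *Let $1/r<a<1$. There are decompositions $d_j^\sharp=d_j^-+d_j^+$ into functions holomorphic for $\operatorname{Re}w>-1/2$ such that, for every bounded interval $I$ and all $x\ge-2^{-j}$,*
$$\int_I|d_j^-(x+it)|^2dt\lesssim2^{(h(a)-1)j}e^{-2^jx},\qquad \int_I|d_j^+(x+it)|^pdt\lesssim2^{(h(ra)-1)j}e^{-2^jx}.$$
*The constants depend only on $p$, $a$ and $I$.*

*Proof.* Let $\Omega(n)$ count the prime factors of $n$ above $y_{j_0}$, with multiplicity. Let $d_{j,m}$ be the part of $d_j$ with $\Omega(n)=m$. It is obtained by averaging rotations of $d_j$ against a character, so $\|d_{j,m}\|_p\le2$. We claim that for $k\in\{2,p\}$ and $0<\rho\le r$,
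$$\int_I|d_{j,m}^\sharp(x+it)|^kdt\lesssim\rho^{-mk/2}\,2^{(\rho-1)j}e^{-2^jx}.\tag{2}$$

For $q\le y_j$, put $z_q(t)=\rho^{\Omega(q)/2}q^{-1/2-x-it}$. Viewing $d_{j,m}$ as a function on a polydisc, we have
$$d_{j,m}(z(t))=\rho^{m/2}d^\sharp_{j,m}(x+it).$$
The choice of $j_0$ gives $|z_q|^2\le2^{-1/2}$. Moreover,
$$|z_q|^2\le\rho^{\Omega(q)}q^{-1}(1+C2^{-j}\log q).$$
Write $z=(z',z'')$, where $z''$ corresponds to the primes in $(y_{j-1},y_j]$. By (F1), the product $\prod(1-|z_q|^2)^{-1}$ is $O(2^{\rho j})$ over the coordinates of $z'$, and $O(1)$ over those of $z''$. Applying (F2) in $z'$ gives
$$|d_{j,m}(z(t))|^k\lesssim2^{\rho j}\,\mathbb E_{\chi'}|d_{j,m}(\chi',z''(t))|^k.\tag{3}$$

Fix $\chi'$ and put $D=d_{j,m}(\chi',\cdot)$. By (F2), $|D(z''(t))|\lesssim\|D\|_2$. Let $\mathcal N$ be the multiplicative semigroup, including $1$, generated by the primes in $(y_{j-1},y_j]$. Since $D$ has no constant term, (F3) and Cauchy–Schwarz give
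$$\int_I|D(z''(t))|^2dt\lesssim\|D\|_2^2\,\sup_l\sum_{\substack{1<n\in\mathcal N\\ l\le\log n<l+1}}\rho^{\Omega(n)}n^{-1-2x}.$$
Write $n=n'q$. For fixed $n'$, the sum over $q$ is $O(2^{-j}e^{-2^jx})$ by (F1). The sum over $n'\in\mathcal N$ is $O(1)$. Hence
$$\int_I|D(z''(t))|^kdt\lesssim2^{-j}e^{-2^jx}\|D\|_2^k\le2^{-j}e^{-2^jx}\|D\|_k^k .$$
Averaging over $\chi'$ and using (3) proves (2).

Let $d_j^-$ be the sum of $d^\sharp_{j,m}$ over $m\le aj\log2$, and let $d_j^+$ be the sum over the remaining $m$. Apply (2) with $(k,\rho)=(2,a)$ to the first sum and with $(k,\rho)=(p,ra)$ to the second. Since $a<1<ra$, the triangle inequality gives geometric series dominated by their terms at $m\approx aj\log2$. These terms are the stated bounds. ∎

**Proof of the positive part of Theorem C(1).** Take $a=a_0$, and choose $\varepsilon>0$ with $\gamma_p+p\varepsilon<\gamma$. Fix a bounded open interval $I$. For each dyadic interval $J$ of length $2^{-j}$ meeting $I$, let
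$$M^\pm(J)=\sup_{t\in J,\ x\ge0}|d_j^\pm(x+it)|.$$
Lemma 1, (1), and the sub-mean value inequality on discs of radius $2^{-j}$ give
$$\sum_J\big(M^-(J)^2+M^+(J)^p\big)\lesssim2^{\gamma_pj}.$$
They also give, locally uniformly in $t$,
$$|d_j^\sharp(x+it)|\lesssim2^j\exp(-2^jx/p)\qquad(x\ge0).\tag{4}$$

Call $J$ bad if $M^-(J)+M^+(J)>2^{-\varepsilon j}$. There are $O(2^{(\gamma_p+p\varepsilon)j})$ bad intervals at level $j$. By Borel–Cantelli, almost every $t_0\in I$ has distance greater than $j^32^{-\gamma j}$ from all bad intervals of level $j$, for all large $j$.

Fix such a $t_0$, and let $0\le x\le1$ and $|t-t_0|\le Cx^\gamma$. Take $j$ large in terms of $t_0$ and $C$. If $x<j^22^{-j}$, then $t$ lies in an interval that is not bad, so $|d_j^\sharp(x+it)|\le2^{-\varepsilon j}$. Otherwise (4) gives the bound $O(2^je^{-j^2/p})$. Thus $\sum d_j^\sharp$ converges uniformly on this closed region, and the limit exists. ∎

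**Proof of the positive part of Theorem C(2).** Take $a=a_1$. Lemma 1 and (1) give
$$\|d_j^\sharp(x+i\,\cdot)\|_{L^2(I)}\lesssim2^{-\alpha_pj}\qquad(|x|\le2^{-j}).$$
Cauchy's formula, applied with a larger interval, bounds the derivative on $x=0$ by $O(2^{(1-\alpha_p)j})$ in $L^2(I)$. Hence $\|d_j^\sharp(i\,\cdot)\|_{W^{\alpha,2}(I)}\lesssim2^{(\alpha-\alpha_p)j}$. Summing over $j$ gives, for every $f\in\mathcal H^p$,
$$\|f(\tfrac12+i\,\cdot)\|_{W^{\alpha,2}(I)}\lesssim\|f\|_p\qquad(0\le\alpha<\alpha_p).\tag{5}$$
∎

**Proof of Theorem A(2), A(3), and Theorem B for $p>2$.** For $0<\lambda<1$, let
$$Z_\lambda=\{\tfrac12+2^{-k}+il\,2^{-\lambda k}:\ k\ge1,\ 0\le l\le2^{\lambda k}\}.\tag{6}$$
This sequence satisfies $\sum x_j^\gamma<\infty$ for every $\gamma>\lambda$.

Let $\gamma_p<\lambda<1$. For every $t_0\in[0,1]$, both $Z_\lambda$ and $Z_*$ contain points tending to $\frac12+it_0$ within $|t-t_0|\le x^\lambda$. By Theorem C(1), a function in $\mathcal H^p$ that vanishes at all but finitely many points of either sequence has nontangential limit zero for almost every $t_0\in[0,1]$. By (F5), it is zero. This proves A(2) and the uniqueness assertion of A(3).

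The sequence $Z_*$ is separated. Its mass $\sum x_j$ in the Carleson box over $I$ is at most
$$\sum_{2^{-k}\le|I|}2^{-k}(1+|I|2^kk^{-2})\lesssim|I|,$$
so it is a Carleson sequence. By the preceding paragraph, the data $(1,0,0,\dots)$ cannot be interpolated on it. ∎

## 4. Lifting Calderón's formula to the Dirichlet group

Fix $R\ge4$; constants may now depend on $R$. Put
$$W=(0,1)\times(-R,R),\qquad B=\{0<\operatorname{Re}w<R-1,\ |\operatorname{Im}w|<R-1\}.$$
For $v$ holomorphic on $B$, write $\|v\|_{\rm Lip}=\sup_B(|v|+|v'|)$.

Fix $\psi\in C_c^\infty((1,2))$ with $\int\psi(\xi)e^{-\xi}d\xi=-1$. Write $\psi(\xi)=\int\kappa(v)e^{iv\xi}dv$, and put $\omega(v)=(1+v^2)|\kappa(v)|$. The function $\omega$ decreases rapidly.

For $(x,\tau)\in W$, let $\mu_{x,\tau}$ be a probability measure on the integers $1\le n\le e^{1/(2x)}$, depending measurably on $(x,\tau)$. Its *associated polynomial* is
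$$P_{x,\tau}(\chi)=\sum_n\sqrt n\,\mu_{x,\tau}(n)\chi(n).$$

**Lemma 2.** *Let $1<p<\infty$, and let $g\in H^k(\Pi)$ for some $1\le k\le\infty$. Define*
$$S(\chi)^2=\iint_W|g'(x+i\tau)|^2\int_{\mathbb R}|P_{x,\tau}(\chi;\tau+xv)|^2\,\omega(v)\,dv\,d\tau\,dx .$$
*If $S\in L^p(G)$, there is $F\in\mathcal H^p$ with*
$$\|F\|_p\lesssim\|S\|_p,\qquad\|F^\sharp-g\|_{\rm Lip}\lesssim\|g\|_{H^k}.$$
*The constants do not depend on the measures $\mu_{x,\tau}$. For fixed measures, $F$ is linear in $g$.*

*Proof.* Normalize $\|g\|_{H^k}=1$, so that $|g'(x+i\tau)|\lesssim x^{-1-1/k}$.

*Step 1: the formula on the half-plane.* Let $\Psi_x(w)=\frac1{2\pi}\int\psi(x\xi)e^{-w\xi}d\xi$. For $\operatorname{Re}w\ge0$, $l\in\{0,1\}$ and every $N$,
$$|\Psi_x^{(l)}(w)|\lesssim_N x^{-1-l}(1+|w|/x)^{-N}.$$
For $w\in\Pi$ we have the absolutely convergent representation
$$g'(w)=\int_0^\infty\!\!\int_{\mathbb R}g'(x+i\tau)\Psi_x'(w-i\tau)\,d\tau\,dx.\tag{7}$$
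Indeed, Fourier inversion gives (7) for $g(w)=e^{-\xi w}$, and hence for $g\in H^2(\Pi)$ by the Paley–Wiener theorem. The general case follows by dominated convergence from $g(w+\eta)/(1+\eta w)$ as $\eta\downarrow0$.

Put
$$Lg(w)=\iint_Wg'(x+i\tau)\Psi_x(w-i\tau)\,d\tau\,dx.$$
For $w\in B$, the part of (7) outside $W$ is $O(1)$. Also $g(1)$ and $Lg(1)$ are $O(1)$. Therefore $\|g-Lg\|_{\rm Lip}\lesssim1$.

*Step 2: lifting the wavelets.* Define the Dirichlet polynomials
$$A_{x,\tau}(s)=\frac1{2\pi}\sum_n\mu_{x,\tau}(n)\sum_q\frac{\log q}q\,\psi(x\log nq)\,(nq)^{1/2+i\tau-s}.$$
Every nonzero term satisfies
$$\log n\le\frac1{2x}<\log q<\frac2x.\tag{8}$$
For each $n$, partial summation and (F1) replace the sum over $q$ by an integral, with an error smaller than any power of $x$. The same holds after differentiating in $s$. In particular,
$$\|A_{x,\tau}^\sharp-\Psi_x(\cdot-i\tau)\|_{\rm Lip}\lesssim x^3.$$
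We set
$$F=\lim_{x_0\downarrow0}\iint_{W\cap\{x>x_0\}}g'(x+i\tau)A_{x,\tau}\,d\tau\,dx.$$
Once convergence in $\mathcal H^p$ is proved, it follows that $\|F^\sharp-Lg\|_{\rm Lip}\lesssim1$.

*Step 3: the norm.* Restrict the integral to $x_0<x<x_1$. By (8), it then has the form $\sum_q\chi(q)b_q(\chi)$ on $G$, where $b_q$ depends only on primes below $q$. This is a sum of martingale differences, a device also used in [C+]. Burkholder's inequality bounds its norm by $C\|(\sum|b_q|^2)^{1/2}\|_p$.

Since $\psi(x\xi)e^{i\tau\xi}=\int x^{-1}\kappa((t-\tau)/x)e^{it\xi}dt$, we have
$$b_q=\frac{\log q}{2\pi\sqrt q}\int_{x_0}^{x_1}\!\!\int_{\mathbb R}H_x(t)q^{it}\,dt\,dx,$$
where
$$H_x(t)=\int_{-R}^Rg'(x+i\tau)\,\frac1x\kappa\Big(\frac{t-\tau}x\Big)P_{x,\tau}(\chi;t)\,d\tau .$$
Only $x<2/\log q$ contributes to $b_q$. Cauchy–Schwarz therefore gives
$$|b_q|^2\lesssim\frac{\log q}q\int_{x_0}^{x_1}\Big|\int H_x(t)q^{it}dt\Big|^2dx.$$
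Group the primes by the integer part of $\log q$. Then (F1), Sobolev's inequality on unit intervals, and Plancherel's theorem give
$$\sum_q|b_q|^2\lesssim\int_{x_0}^{x_1}\!\!\int_{\mathbb R}|H_x(t)|^2(1+t^2)\,dt\,dx.$$
Apply Cauchy–Schwarz in $\tau$ and substitute $t=\tau+xv$. The last expression is then at most a constant times the part of $S^2$ with $x_0<x<x_1$. Dominated convergence shows that the limit defining $F$ exists and that $\|F\|_p\lesssim\|S\|_p$. ∎

## 5. Choosing the lift when $p>2$

**Lemma 3.** *Let $r>1$, $a>0$, $0<\gamma\le1$ and $\varepsilon>0$, and put*
$$\theta=\min\{h(ra),\ rh(a)-(r-1)\gamma\}.$$
*There is a measurable family of probability measures $\mu_x$ on $\{n\le e^{1/(2x)}\}$, $0<x<1$, whose associated polynomials satisfy*
$$\mathbb E\Big(\int|P_x(\chi;\tau)|^2\,d\nu(\tau)\Big)^r\lesssim x^{\theta-\gamma-\varepsilon}$$
*for every positive measure $\nu$ on $[-R,R]$ such that $\nu(I)\le(|I|/x)^\gamma$ for all intervals with $|I|\ge x$. The constant does not depend on $x$ or $\nu$.*

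*Proof.* Fix an integer $N\ge r$, a large integer $K$, and a small $\eta>0$. Constants may depend on these. When $x$ is bounded away from zero, take $\mu_x=\delta_1$. We may therefore assume that $x$ is small.

*Construction.* Define $\ell$ by $x=e^{-(K+1)\ell}$, and put $m=\lfloor a\ell\rfloor$. For $1\le i\le K$, let
$$\mathcal P_i=\{q:e^{(i-1)\ell}<\log q\le e^{i\ell}\},\qquad \delta_i=e^{-(i-1)\ell}.$$
Put $V_i=\sum_{q\in\mathcal P_i}1/q=\ell+O(1)$ and $X_i=\sum_{q\in\mathcal P_i}\chi(q)/\sqrt q$. We abbreviate $X_i(\chi;\tau)$ to $X_i(\tau)$.

From each $\mathcal P_i$ draw $m$ primes independently, with probabilities $1/(qV_i)$. Let $\mu_x$ be the law of the product $n$ of all these primes. For small $x$ we have $\log n\le Kme^{K\ell}\le1/(2x)$, and
$$P_x=\prod_{i=1}^K(X_i/V_i)^m.$$

*A joint tail bound.* Suppose $k\le N$ and $\tau_1,\dots,\tau_k\in[-R,R]$ are pairwise $\delta_i$-separated. We claim that, uniformly for $y\ge0$,
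$$\mathbb P\big(|X_i(\tau_l)|^2\ge y\ell^2\text{ for all }l\le k\big)\lesssim e^{-(1-\eta)ky\ell}.\tag{9}$$

For $\delta_i\le|t|\le2R$, (F1) shows that $\mathbb E\,X_i(t)\overline{X_i(0)}$ differs by $O(1)$ from the integral of $e^{\sqrt{-1}\,tv}/v$ over $1/\delta_i<v<e^\ell/\delta_i$. This integral is $O(1)$. Hence, for any unimodular $\zeta_1,\dots,\zeta_k$,
$$\sum_l\zeta_lX_i(\tau_l)=\sum_qc_q\chi(q)\quad\text{with}\quad\sum_q|c_q|^2=k\ell+O(1).$$
The inequality $\mathbb Ee^{2\operatorname{Re}(c\chi(q))}\le e^{|c|^2}$ gives, for $T\ge0$,
$$\mathbb P\Big(\operatorname{Re}\sum c_q\chi(q)\ge T\Big)\le\exp\Big(-T^2\Big/\sum|c_q|^2\Big).$$
On the event in (9), some choice of $M$-th roots of unity $\zeta_l$ makes the real part at least $k\ell\sqrt y\cos(\pi/M)$. Fix $M\ge3$ with $\cos^2(\pi/M)>1-\eta/2$. A union bound over the $M^k$ choices proves (9) for large $\ell$.

*Moments of level sets.* For $y\in(0,\infty)^K$, put $\lambda_i=(1-\eta)\ell y_i$ and
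$$Y_y=\nu\{\tau:|X_i(\tau)|^2\ge y_i\ell^2\text{ for all }i\}.$$
The blocks are independent and $\nu(\mathbb R)\lesssim x^{-\gamma}$. Thus (9) gives
$$\mathbb EY_y\lesssim x^{-\gamma}e^{-\sum_i\lambda_i}.$$

Given $\tau_1,\dots,\tau_N$, put $\Delta_1=\infty$ and $\Delta_l=\min_{l'<l}|\tau_l-\tau_{l'}|$. For each $i$, the points $\tau_l$ with $\Delta_l\ge\delta_i$ are pairwise $\delta_i$-separated. Hence
$$\mathbb EY_y^N\lesssim\int\prod_{l=1}^N\exp\Big(-\sum_{i:\,\delta_i\le\Delta_l}\lambda_i\Big)\,d\nu(\tau_1)\cdots d\nu(\tau_N).$$
The set $\{i:\delta_i\le\Delta_l\}$ equals $\{i:i>j\}$ for some $0\le j\le K$. For fixed earlier points, the $\tau_l$ giving a specified $j$ have $\nu$-measure $O(e^{\gamma(K+2-j)\ell})$. For $j\ge1$ this follows from $\Delta_l<\delta_j$, and for $j=0$ from the bound on total mass.

Integrating in the order $\tau_N,\dots,\tau_1$ gives
$$\mathbb EY_y^N\lesssim x^{-\gamma}e^{-\sum_i\lambda_i}D^{N-1},\qquad D=e^{2\ell}\max_{0\le j\le K}\prod_{i>j}e^{\gamma\ell-\lambda_i}.$$
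Hölder's inequality between the first and $N$-th moments gives the same bound with $r$ in place of $N$. Therefore
$$\|Y_y\|_r\lesssim x^{-\gamma/r}e^{2\ell}\sum_{j=0}^K\ \prod_{i\le j}e^{-\lambda_i/r}\prod_{i>j}e^{-\lambda_i+\gamma\ell(1-1/r)}.\tag{10}$$

*Summing the level sets.* Since $(\ell/V_i)^{2m}=O(1)$, the layer-cake formula and Minkowski's inequality give
$$\Big\|\int|P_x(\chi;\tau)|^2d\nu(\tau)\Big\|_r\lesssim\int_{(0,\infty)^K}\|Y_y\|_r\prod_imy_i^{m-1}\,dy.$$
For fixed $c>0$, Stirling's formula gives
$$\int_0^\infty my^{m-1}e^{-(1-\eta)c\ell y}dy=\frac{m!}{((1-\eta)c\ell)^m}\lesssim\ell\,(1-\eta)^{-a\ell}e^{-c\ell h(a/c)}.$$
Use this in (10), with $c=1/r$ for $i\le j$ and $c=1$ for $i>j$. By the definition of $\theta$, each block contributes $O(\ell(1-\eta)^{-a\ell}e^{-\ell\theta/r})$. The norm is therefore
$$\lesssim x^{-\gamma/r}e^{2\ell}\,\ell^K(1-\eta)^{-aK\ell}e^{-K\ell\theta/r}.$$
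Since $x=e^{-(K+1)\ell}$, this is $O(x^{(\theta-\gamma-\varepsilon)/r})$ when $K$ is large and $\eta$ is small. ∎

**Corollary 4.** *Let $p=2r>2$, and let $a,\gamma,\varepsilon,\theta$ be as in Lemma 3. Suppose that $g\in H^\infty(\Pi)$ satisfies*
$$x\int_I|g'(x+i\tau)|^2d\tau\le\Lambda(x)\,(|I|/x)^\gamma\qquad(0<x<1,\ |I|\ge x).$$
*If the integral below is finite, there is $F\in\mathcal H^p$, linear in $g$, such that*
$$\|F\|_p^2\lesssim\int_0^1\Lambda(x)\,x^{(\theta-\gamma-\varepsilon)/r}\,\frac{dx}x,\qquad\|F^\sharp-g\|_{\rm Lip}\lesssim\|g\|_\infty.$$

*Proof.* Apply Lemma 2 with $\mu_{x,\tau}=\mu_x$. Estimate $\|S\|_p^2=\|S^2\|_r$ by Minkowski's inequality in $x$ and $v$. The shift by $xv$ disappears because Haar measure is invariant under $\beta(-xv)$. Then apply Lemma 3 to $d\nu=\Lambda(x)^{-1}x|g'(x+i\tau)|^2d\tau$ on $[-R,R]$. ∎

**Sharpness in Theorem C(2).** It suffices to consider $\alpha<1$. Suppose that all boundary functions lie in $W^{\alpha,2}(0,1)$. By (5) for $L^2$ and the closed graph theorem, the boundary map $\mathcal H^p\to W^{\alpha,2}(0,1)$ is bounded.

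Apply Corollary 4 to $g(w)=e^{-\xi w}$, with $a=a_1$, $\gamma=1$ and $\Lambda(x)=(x\xi)^2e^{-2x\xi}$. By (1), $\theta=1-p\alpha_p$. Hence $\|F\|_p\lesssim\xi^{\alpha_p+\varepsilon}$ for small $\varepsilon$ and large $\xi$.

The boundary function of $F$ on $(0,1)$ is $e^{-i\xi t}$ plus a function of bounded Lipschitz norm. Its $W^{\alpha,2}$ norm is therefore at least $c\xi^\alpha-C$. Letting $\xi\to\infty$ and then $\varepsilon\to0$ gives $\alpha\le\alpha_p$. ∎

## 6. Functions with prescribed zeros

We now prove Theorem A(1). Fix $0<\gamma<\gamma_p$, and write the given sequence as $\frac12+Z$ with $Z\subset\Pi$. Choose a bounded infinite set $Z'\subset\Pi$, disjoint from $Z$, with $\sum_{w\in Z'}(\operatorname{Re}w)^\gamma<\infty$. It will ensure that our function is nonzero. Choose $R$ so that $Z\cup Z'\subset\{|w|<R-3\}$.

For an interval $I$, let $\widehat I=\{x+it:0<x<|I|,\ t\in I\}$. For functions on $\Pi$, not necessarily holomorphic, put
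$$[g]^2=\sup_I|I|^{-\gamma}\iint_{\widehat I}|\nabla g|^2x^\gamma\,dx\,dt.$$
Then
$$[g]\le\|\nabla g\|_{L^2(\Pi)},\qquad[g_1g_2]\le\|g_1\|_\infty[g_2]+\|g_2\|_\infty[g_1].\tag{11}$$
Let $X$ be the Banach algebra of holomorphic functions on $\Pi$ with finite norm $\|g\|_\infty+[g]$. It is the half-plane version of $H^\infty\cap Q_\gamma$. By (11), it contains $z(w)=(w-R)/(w+R)$.

**Step 1: an extension operator.** By the sub-mean value inequality, each $g\in X$ satisfies the hypothesis of Corollary 4 with $\Lambda=C[g]^2$. Take $a=a_0$, so that $\theta=\gamma_p$, and take $\varepsilon<\gamma_p-\gamma$. We obtain a bounded linear map $\mathcal E:X\to\mathcal H^p$ such that
$$\mathcal Kg:=(\mathcal Eg)^\sharp-g\quad\text{satisfies}\quad\|\mathcal Kg\|_{\rm Lip}\lesssim\|g\|_X.$$

Let $Y$ be the space of holomorphic functions $v$ on $B$ with finite norm $\|v\|_\infty+\|v'\|_{L^2(B)}$. By Arzelà–Ascoli and dominated convergence, $\mathcal K:X\to Y$ is compact.

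**Step 2: a substitute for Blaschke products.** This is the product of Shapiro and Shields [SS2], in the complete Pick form of [AM]. Let $(w_j)$ be either $Z$ or $Z\cup Z'$.

Consider the Hilbert space on $\Pi$ with reproducing kernel $(w+\bar\zeta)^{-\gamma}$. By the Laplace transform, its squared norm is a constant multiple of $\iint_\Pi|g'|^2x^\gamma$. The rescaled kernel
$$k(w,\zeta)=\big(1-z(w)\overline{z(\zeta)}\big)^{-\gamma}$$
has the same multipliers. The Taylor coefficients of $1-(1-t)^\gamma$ are nonnegative, so $1-1/k(w,\zeta)=\langle b(w),b(\zeta)\rangle$ for a map $b$ into the open unit ball of $\ell^2$.

Put $c_j=\|b(w_j)\|>0$ and $l_j(w)=\langle b(w),b(w_j)\rangle/c_j$. The kernel
$$\big(1-l_j(w)\overline{l_j(\zeta)}\big)k(w,\zeta)=1+\big(\langle b(w),b(\zeta)\rangle-l_j(w)\overline{l_j(\zeta)}\big)k(w,\zeta)$$
is positive semidefinite. Hence $l_j$ is a contractive multiplier. By von Neumann's inequality, so is
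$$\varphi_j=\frac{c_j-l_j}{1-c_jl_j}=\frac{1-k(\cdot,w_j)/k(w_j,w_j)}{\sqrt{1-1/k(w_j,w_j)}}.$$
The only zero of $\varphi_j$ in the closed half-plane is $w_j$.

We have $\sum1/k(w_j,w_j)\asymp\sum(\operatorname{Re}w_j)^\gamma<\infty$. Thus $\varphi=\prod\varphi_j$ converges locally uniformly in $\Pi$ to a contractive multiplier whose zero sequence is $(w_j)$.

On the compact set $\{\operatorname{Re}w\ge0,\ R-2\le|w|\le R-1\}$, the functions $k(\cdot,w_j)$ are uniformly bounded. The product converges uniformly there, so $|\varphi|$ is bounded below on this set.

Finally, $\varphi\in X$. For an interval $I$ with centre $t_I$, put
$$g_I(w)=\Big(\frac{|I|}{w+|I|-it_I}\Big)^\gamma.$$
Its squared Hilbert norm is comparable to $|I|^\gamma$, and $|g_I|\gtrsim1$ on $\widehat I$. The identity $\varphi'g_I=(\varphi g_I)'-\varphi g_I'$ therefore gives $[\varphi]\lesssim1$.

From now on, $\varphi_Z$ denotes the product for $Z$, and $\varphi$ the product for $Z\cup Z'$.

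**Step 3: removing the error.** We use a $\bar\partial$-correction, as in [Se]. Fix $\vartheta\in C_c^\infty(\{|w|<R-1\})$ equal to $1$ for $|w|\le R-2$. For $v\in Y$, define
$$U=\frac1{\pi w}*\Big(\mathbf 1_\Pi\,\frac{v\,\bar\partial\vartheta}{\varphi}\Big),\qquad\mathcal Tv=\vartheta v-\varphi U.$$
The density in parentheses is bounded and compactly supported. Since the Beurling transform is bounded on $L^2$,
$$\|U\|_\infty+\|\nabla U\|_2\lesssim\|v\|_\infty.$$
We have $\bar\partial(\mathcal Tv)=0$ on $\Pi$, so (11) shows that $\mathcal T:Y\to X$ is bounded. Near each point of $Z\cup Z'$, the function $U$ is holomorphic and $v-\mathcal Tv=\varphi U$. Thus $v-\mathcal Tv$ vanishes on $Z\cup Z'$, counting multiplicities.

The operator $\mathcal T\mathcal K$ is compact on $X$, so the range of $\mathrm{Id}+\mathcal T\mathcal K$ has finite codimension. Hence there are $g\in X$ and a nonzero polynomial $Q$ with
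$$g+\mathcal T\mathcal Kg=\varphi_Z\,Q(z).$$
Put $f=\mathcal Eg\in\mathcal H^p$. On $B$,
$$f^\sharp-\varphi_ZQ(z)=\mathcal Kg-\mathcal T\mathcal Kg,$$
and the right side vanishes on $Z\cup Z'$, counting multiplicities. Therefore $f^\sharp$ vanishes on $Z$ and is nonzero at all but finitely many points of $Z'$. This proves Theorem A(1). ∎

**Sharpness in Theorem C(1).** Let $0<\gamma<\gamma_p$. Apply Theorem A(1), with an exponent in $(\gamma,\gamma_p)$, to the sequence $Z_\gamma$ from (6). This gives a nonzero $f\in\mathcal H^p$ vanishing on $Z_\gamma$.

For almost every $t_0\in[0,1]$, the nontangential limit of $f$ exists by §3 and is nonzero by (F5). But zeros of $f$ tend to $\frac12+it_0$ within $|t-t_0|\le x^\gamma$. So $f$ has no limit in that region. ∎

## 7. Interpolation for $p\le2$

For $p<2$ we let the lift depend on the function.

**Proposition 5.** *Let $1<p<2$ and $g\in H^p(\Pi)$. There is $F\in\mathcal H^p$ with*
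$$\|F\|_p+\|F^\sharp-g\|_{\rm Lip}\lesssim\|g\|_{H^p}.$$

*Proof.* Assume $g\ne0$. We first apply the tent decomposition of Coifman, Meyer and Stein [CMS]. The area function
$$Ag(t)=\Big(\iint_{|\tau-t|<x}|g'(x+i\tau)|^2d\tau\,dx\Big)^{1/2}$$
is positive and lower semicontinuous, and $\|Ag\|_p\lesssim\|g\|_{H^p}$. For $k\in\mathbb Z$, let $O_k=\{Ag>2^k\}$. Let $O_k^*$ be the open set where the uncentred maximal function of $\mathbf 1_{O_k}$ exceeds $1/2$. Then
$$\sum_k2^{kp}|O_k^*|\lesssim\|g\|_{H^p}^p.\tag{12}$$

For each component $I$ of $O_k^*$, let $T_{k,I}$ consist of those $(x,\tau)\in W$ for which $(\tau-x,\tau+x)$ is contained in $I$ but not in $O_{k+1}^*$. These sets partition $W$. For such a point, at least half of $(\tau-x,\tau+x)$ lies in $I\setminus O_{k+1}$. Hence
$$\iint_{T_{k,I}}x|g'|^2\le\int_{I\setminus O_{k+1}}(Ag)^2\le4^{k+1}|I|.\tag{13}$$

*The measures.* Fix a nonempty $T_{k,I}$. Put $\delta=\min(|I|,1)$ and $N=e^{1/(4\delta)}$, so that $x\le\delta$ on $T_{k,I}$. For $(x,\tau)\in T_{k,I}$, let $\mu_{x,\tau}$ be the law of $n_1n_2$, where the factors are independent and chosen as follows:

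- $n_1\le N$ has probability proportional to $d_{2/p}(n_1)/n_1$, where $d_{2/p}(n)$ are the Dirichlet coefficients of $\zeta^{2/p}$;
- $n_2\le e^{1/(4x)}$ has no prime factor $\le N$, and has probability proportional to $1/n_2$.

The associated polynomial factors as $P_{x,\tau}=PQ_x$. Here $P$ involves only primes $\le N$, and $Q_x$ only primes $>N$.

The normalizing sum for $n_2$ is at least
$$\prod_{q\le N}(1-1/q)\sum_{n\le e^{1/(4x)}}\frac1n\gtrsim\frac\delta x.$$
Its reciprocal equals $\|Q_x\|_2^2$, so $\|Q_x\|_2^2\lesssim x/\delta$.

The normalizing sum for $n_1$ satisfies the standard estimate $\sum_{n\le N}d_{2/p}(n)/n\asymp\delta^{-2/p}$. Before normalization, $P$ is a partial sum of
$$\prod_{q\le N}(1-\chi(q)q^{-1/2})^{-2/p}.$$
The $p$-th moment of this product is $\prod_{q\le N}(1-1/q)^{-1}\lesssim1/\delta$. Thus (F4) gives $\|P\|_p^p\lesssim\delta$.

*The square function.* Use (F4) with a dilate of a Schwartz function whose Fourier transform equals $\xi$ on $[0,1]$. This gives Bernstein's inequality $\|\partial_tP(\cdot\,;t)\|_p\lesssim\delta^{-1}\|P\|_p$. By Sobolev's inequality, every interval $J$ of length $\delta$ satisfies
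$$\mathbb E\sup_{t\in J}|P(\chi;t)|^p\lesssim\delta.$$
Fix $t_I\in I\cap[-R,R]$, and put
$$M(\chi)=\sup_t|P(\chi;t)|\,(1+|t-t_I|/\delta)^{-2/p}.$$
Summing over a partition of $\mathbb R$ into intervals of length $\delta$ gives $\mathbb EM^p\lesssim\delta$.

Let $S_{k,I}^2$ be the contribution of $T_{k,I}$ to $S^2$ in Lemma 2. On $T_{k,I}$ we have $|\tau+xv-t_I|\le(2R+|v|)\delta$. Averaging over the primes above $N$ and using (13), we get
$$\mathbb E\big[S_{k,I}^2\,\big|\,\chi(q),\ q\le N\big]\lesssim\frac{M^2}\delta\iint_{T_{k,I}}x|g'|^2\lesssim\frac{M^24^k|I|}\delta.$$
Since $p<2$ and $|I|\ge\delta$, Jensen's inequality gives
$$\mathbb ES_{k,I}^p\lesssim\delta\,(4^k|I|/\delta)^{p/2}\le2^{kp}|I|.$$
Finally, $S^p\le\sum_{k,I}S_{k,I}^p$. By (12), $\|S\|_p\lesssim\|g\|_{H^p}$, and Lemma 2 completes the proof. ∎

**Proof of Theorem B for $p\le2$.** Let $(s_j)$ be a bounded Carleson sequence. The case $p=2$ is the theorem of [OSe]. By the open mapping theorem, it provides $e_j\in\mathcal H^2$ with $e_j(s_l)=\delta_{jl}$ and $\|e_j\|_2^2\lesssim x_j$.

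*The case $0<p\le1$.* Put $k_j(s)=\zeta(s+\bar s_j)/\zeta(1+2x_j)$. Then $k_j(s_j)=1$ and $\|k_j\|_2^2\asymp x_j$. Its powers, defined by the Euler product, lie in every $\mathcal H^k$ with $k<\infty$. Hölder's inequality gives
$$\|e_jk_j^{2/p-1}\|_p^p\le\|e_j\|_2^p\,\|k_j\|_2^{2-p}\lesssim x_j.$$
By the $p$-triangle inequality, $\sum v_je_jk_j^{2/p-1}$ converges in $\mathcal H^p$, and it interpolates $(v_j)$.

*The case $1<p<2$.* Choose $R$ so that all the points $s_j-\frac12$ lie in $B$, and suppose that $\sum|v_j|^px_j=1$. The Shapiro–Shields theorem [SS1] gives $g\in H^p(\Pi)$ with $g(s_j-\frac12)=v_j$ and $\|g\|_{H^p}\lesssim1$.

Take $F$ from Proposition 5. The errors $\epsilon_j=v_j-F(s_j)$ satisfy $|\epsilon_j|\le C$, with $C$ independent of the data. Since $\sum x_j<\infty$, we can fix $J$ with $C^p\sum_{j>J}x_j\le2^{-p}$. Then
$$F+\sum_{j\le J}\epsilon_je_j$$
has $\mathcal H^p$ norm $O(1)$ and interpolates the data up to an error of weighted $\ell^p$ norm at most $1/2$. Iterating on the error and summing the resulting geometric series gives an exact interpolant. ∎
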